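\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Minimal submanifolds of the sphere]{A sharp isoperimetric inequality for minimal submanifolds of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\Sigma$ be a compact $k$-dimensional minimal submanifold of the unit sphere, of codimension at most $2$, which has the same volume as a geodesic ball $B \subset S^k$. For $k \leq 4$, we prove that $|\partial \Sigma| \geq |\partial B|$, with equality only for totally geodesic balls. We prove the same for $k \leq 26$ if $B$ is no larger than a hemisphere, and in every dimension if the radius of $B$ is at most $\arctan 9 \approx 0.93 \cdot \frac{\pi}{2}$.
\end{abstract}
\maketitle

\section{Introduction}

Geodesic balls solve the isoperimetric problem on the unit sphere $S^k$, $k \geq 2$. The perimeter and the volume of a ball of radius $R$ are
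\[P(R) = |S^{k-1}| \, \sin^{k-1} R, \qquad V(R) = \int_0^R P(r) \, dr,\]
so this classical fact takes the following form:

\begin{theorem}[cf. \cite{Schmidt}]
\label{classical}
If $\Sigma$ is a smooth domain in $S^k$ with $|\Sigma| = V(R)$, then $|\partial \Sigma| \geq P(R)$.
\end{theorem}

An old problem, which goes back to T.~Carleman \cite{Carleman}, asks whether minimal submanifolds satisfy the same isoperimetric inequality as totally geodesic ones; see \cite{Choe} for a survey. In Euclidean space, F.~Almgren \cite{Almgren} proved this for area-minimizing submanifolds, and S.~Brendle proved it for all minimal submanifolds of codimension at most $2$:

\begin{theorem}[cf. \cite{Brendle2}]
\label{euclidean}
If $\Sigma$ is a compact $k$-dimensional minimal submanifold of $\mathbb{R}^{k+2}$, then $|\partial \Sigma| \geq k \, |B^k|^{\frac{1}{k}} \, |\Sigma|^{\frac{k-1}{k}}$.
\end{theorem}

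For free boundary minimal submanifolds of the unit ball, this inequality had been obtained earlier in \cite{Brendle1}, in every codimension. Recent related work includes an extension of Theorem \ref{euclidean} to varifolds \cite{Tsiamis} and several sharp Sobolev inequalities on submanifolds \cite{Case-Mengesha}, \cite{Xu-Zhu}.

Much less is known for minimal submanifolds of the sphere. By the Gauss equation, their Ricci curvature is at most $k-1$, so the L\'evy-Gromov theorem gives no comparison with $S^k$. The Riemannian version of Theorem \ref{euclidean} in \cite{Brendle3} needs an ambient space with Euclidean volume growth. For minimal disks, the sharp inequality $|\partial \Sigma|^2 \geq 4\pi \, |\Sigma| - |\Sigma|^2$ follows from a theorem of G.~Bol \cite{Bol}. For minimal surfaces of arbitrary topology in a hemisphere, J.~Choe and R.~Gulliver \cite{Choe-Gulliver} proved it with $2\pi$ in place of $4\pi$. They also obtained sharp bounds for a weighted volume under additional hypotheses. In higher dimensions, D.~Hoffman and J.~Spruck \cite{Hoffman-Spruck} proved a non-sharp inequality for small volumes.

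In this paper, we extend Theorem \ref{classical} to minimal submanifolds of codimension at most $2$. Submanifolds are smooth, and may be immersed. Let
\[R_k = \pi \quad \text{for $k = 2,3,4$}, \qquad R_k = \arctan \frac{9(k-1)}{k} + \frac{3}{k} \quad \text{for $k \geq 5$}.\]
Note that $R_k > \frac{\pi}{2}$ for $k \leq 26$, and $R_k > \arctan 9$ for all $k$.

\begin{theorem}
\label{main.theorem}
Let $\Sigma$ be a compact $k$-dimensional minimal submanifold of $S^{k+2}$ with boundary $\partial \Sigma$. Suppose that $|\Sigma| = V(R)$, where $0 < R < R_k$. Then
\[|\partial \Sigma| \geq P(R).\]
Equality holds if and only if $\Sigma$ is a geodesic ball in a totally geodesic $S^k$.
\end{theorem}

We make no assumption on the topology or stability of $\Sigma$, and $\Sigma$ need not lie in a hemisphere. For $k \leq 4$, the theorem covers every volume less than $|S^k|$, which is the least volume of a closed minimal submanifold. To our knowledge, it is new even for surfaces in $S^3$:

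\begin{corollary}
Every compact two-dimensional minimal surface $\Sigma$ in $S^3$ or $S^4$ satisfies $|\partial \Sigma|^2 \geq 4\pi \, |\Sigma| - |\Sigma|^2$.
\end{corollary}

The theorem also gives a spherical counterpart of the area bound in \cite{Brendle1}, in which the ball is replaced by an arbitrary convex domain:

\begin{corollary}
\label{free.boundary}
Let $\Omega \subset S^{k+2}$ be a smooth convex domain which contains a geodesic ball of radius $R < \min \{\frac{\pi}{2},R_k\}$. Let $\Sigma$ be a compact $k$-dimensional minimal submanifold of $\Omega$ whose boundary lies in $\partial \Omega$, and which meets $\partial \Omega$ orthogonally there. Then $|\Sigma| \geq V(R)$.
\end{corollary}

When $\Omega$ is a geodesic ball and $k \in \{2,4,6\}$, this is due to B.~Freidin and P.~McGrath \cite{Freidin-McGrath1}, \cite{Freidin-McGrath2}, who allow any codimension.

The proof of Theorem \ref{main.theorem} starts from the Alexandrov-Bakelman-Pucci method, as used by X.~Cabr\'e \cite{Cabre} for domains and by Brendle \cite{Brendle2} for submanifolds; see \cite{Brendle4} for a survey. We solve a nonlinear Neumann problem on $\Sigma$, and touch the solution from below by the functions $-\log(1-\langle \xi,x \rangle)$, where $\xi$ ranges over a ball in $\mathbb{R}^{k+3}$. Such functions are familiar as cost functions in geometric optics (cf. \cite{Gutierrez-Huang}, \cite{Wang}). In \cite{Brendle2}, one integrates over $\xi$ with respect to a positive measure. That is not enough for our purposes. We use two further facts: almost every $\xi$ has just one point of contact in $S^{k+2}$, and the parameters $\xi$ with a given point of contact form a three-dimensional convex set. A monotonicity property of convex sets in $\mathbb{R}^3$ then allows us to differentiate the area formula with respect to $|\xi|$. The outcome is an inequality which contains an arbitrary nonnegative weight. We find the weight which gives the isoperimetric inequality in closed form, and verify it by a residue calculation.

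The hypothesis $R < R_k$ serves to keep our weights positive. For $k \geq 5$ they do change sign when the radius is large, and we leave the range $R_k \leq R < \pi$ open, as well as the case of codimension greater than $2$.

\section{Proof of Theorem \ref{main.theorem}}

We first record that
\begin{equation}
\label{concavity}
P(R) \leq P(r) + (k-1) \cot r \, (V(R)-V(r))
\end{equation}
for all $r,R \in (0,\pi)$, with equality only if $r=R$. Indeed, $\frac{dP}{dV} = (k-1) \cot r$, so $P$ is a strictly concave function of $V$. Since this function vanishes at $0$, it is strictly subadditive. We may therefore assume that $\Sigma$ is connected. A closed minimal submanifold has volume at least $|S^k|$ (see e.g. \cite{Brendle1}, Corollary 3), so $\partial \Sigma \neq \emptyset$. We denote by $\nu$ the outward conormal, by $g$ the induced metric, and by $A$ and $N_x \Sigma$ the second fundamental form and the normal space of $\Sigma$ in $S^{k+2}$. We write $x$ both for a point of $\Sigma$ and for its position in $\mathbb{R}^{k+3}$.

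The construction depends on two angles $\alpha,\beta \in (0,\frac{\pi}{2})$, to be chosen later. Put
\[r = \alpha+\beta, \qquad z_0 = \cos \alpha, \qquad y_0 = \sin \alpha \cot \beta, \qquad L_0 = y_0+z_0.\]
For $z \in [z_0,1]$, we define
\[S = \sqrt{z^2-z_0^2}, \qquad y = \sqrt{S^2+y_0^2}, \qquad L = y+z,\]
and
\[F(z) = k-1 + \frac{1}{z^2} - \frac{k}{zL}.\]
We consider the Neumann problem
\begin{equation}
\label{pde}
\Delta u = F(z) \quad \text{in $\Sigma$}, \qquad \langle \nabla u,\nu \rangle = c \quad \text{on $\partial \Sigma$},
\end{equation}
where $c$ is a constant and
\[z = \max \big \{ (1+|\nabla u|^2)^{-\frac{1}{2}},z_0 \big \}.\]
By the divergence theorem, every solution satisfies
\begin{equation}
\label{flux}
c \, |\partial \Sigma| = \int_\Sigma F(z).
\end{equation}

\begin{lemma}
\label{existence}
There is exactly one number $c = c(\alpha,\beta)$ for which (\ref{pde}) has a solution $u \in C^2(\Sigma)$. It depends continuously on $\alpha$ and $\beta$.
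\end{lemma}

\textbf{Proof.}
The expression $F(z)$ is a bounded Lipschitz function of $\nabla u$, which we denote by $\mathscr{F}(\nabla u)$. Given $w \in C^1(\Sigma)$, let $u$ be the solution with mean value zero of the linear problem
\[\Delta u = \mathscr{F}(\nabla w), \qquad \langle \nabla u,\nu \rangle = \frac{1}{|\partial \Sigma|} \int_\Sigma \mathscr{F}(\nabla w).\]
For each $p<\infty$, the $W^{2,p}$-norm of $u$ is bounded independently of $w$. Thus $w \mapsto u$ is a continuous map from $C^1(\Sigma)$ into a compact subset of $C^1(\Sigma)$. By Schauder's theorem, it has a fixed point $u$. Since $\mathscr{F}(\nabla u)$ is H\"older continuous, $u \in C^2(\Sigma)$.

Suppose that $(u,c)$ and $(\tilde{u},\tilde{c})$ are solutions with $c > \tilde{c}$. Then $w = u-\tilde{u}$ attains its minimum in the interior, and $|\Delta w| \leq C \, |\nabla w|$. The strong maximum principle shows that $w$ is constant, a contradiction. Hence $c$ is unique. The $W^{2,p}$-bound is locally uniform in $\alpha$ and $\beta$, so continuity follows from compactness and uniqueness. \\

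The next lemma is the step which requires the codimension to be at most $2$. The derivative of the function $\frac{1}{2} E$ below is the expression in Kirchhoff's formula for the wave equation in $\mathbb{R}^3$. We write points of $\mathbb{R}^3$ as $(t,v) \in \mathbb{R} \times \mathbb{R}^2$, and denote by $B^n_a$ the open ball of radius $a$ about the origin in $\mathbb{R}^n$.

\begin{lemma}
\label{convex}
Let $J: B^3_S \to [0,\infty)$ be a function such that $\{J \geq \lambda\}$ is convex and relatively closed for each $\lambda>0$. Suppose that $J(t,v) \leq j(t)$, where $j$ is nonincreasing. Put $E(0)=0$ and
\[E(a) = \frac{1}{2\pi a} \int_{\partial B^3_a} J.\]
Then
\[E(b) - E(a) \leq \int_{\{a < |t| < b\}} j(t) \, dt\]
whenever $0 \leq a < b < S$.
\end{lemma}

\textbf{Proof.}
For a set $K \subset \mathbb{R}^3$, let $e_K(s) = \frac{1}{2\pi s} \, |K \cap \partial B^3_s|$ and $e_K(0)=0$. Fix $\lambda>0$ such that the compact convex set $K = \{J \geq \lambda\} \cap \bar{B}^3_b$ is nonempty. Let $p$ be a point of $\partial K$ closest to the origin. Put $d = |p|$ if $0 \in K$, and $d = -|p|$ otherwise. In both cases, $K$ has a supporting half-space at $p$ of the form $H = \{\langle \cdot,n \rangle \leq d\}$, where $|n|=1$. By Archimedes' theorem, $e_H(s)$ is the length of $(-s,s) \cap (-\infty,d]$.

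We claim that $e_H - e_K = e_{H \setminus K}$ is nondecreasing. This function is nonnegative and vanishes for $s \leq |p|$, so it suffices to consider $s > |p|$. The ray from $p$ in the direction $\theta \in S^2$ meets $\partial B^3_s$ at distance
\[l = T - \langle p,\theta \rangle, \qquad \text{where } T = \sqrt{s^2-|p|^2+\langle p,\theta \rangle^2}.\]
The cosine of the angle between this ray and the normal to $\partial B^3_s$ equals $\frac{T}{s}$. Therefore,
\[e_{H \setminus K}(s) = \frac{1}{2\pi} \int_{S^2} 1_{H \setminus K}(p+l\theta) \, \frac{l^2}{T} \, d\theta.\]
Since $p \in K \cap \partial H$ and $K$ is convex, the first factor is nondecreasing in $s$. The second factor equals $T - 2\langle p,\theta \rangle + \frac{\langle p,\theta \rangle^2}{T}$, which is increasing in $s$ because $T > |\langle p,\theta \rangle|$. This proves the claim.

The set $K$ contains a point with $t \geq d$, namely $(|p|,0)$ if $0 \in K$, and $p$ otherwise. Hence $j(t) \geq \lambda$ for $t \leq d$. Consequently,
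\[e_K(b)-e_K(a) \leq e_H(b)-e_H(a) \leq |\{t: a<|t|<b, \, j(t) \geq \lambda\}|.\]
The assertion follows by integrating over $\lambda$. \\

Given a function $\rho$ on the interval $(z_0^2,1)$, we define
\[\mathscr{T}\rho(z) = z \int_{-S}^S \Big ( \frac{y-t}{L} \Big )^k \, \rho(z^2-t^2) \, dt\]
for $z \in (z_0,1]$. The following is the main estimate. Note that the ball on the left hand side has dimension $k+1$, rather than $k+3$.

\begin{lemma}
\label{abp}
Let $u$ be a solution of (\ref{pde}) with $c \geq \tan \alpha$, and let $U = \{z>z_0\} \subset \Sigma$. Then
\[\int_{B^{k+1}_{\sin \alpha}} \rho(1-|\xi|^2) \, d\xi \leq \int_U \mathscr{T}\rho(z)\]
for every Borel function $\rho \geq 0$. If $\rho>0$ and the two sides are finite and equal, then
\begin{equation}
\label{rigidity}
A = 0, \qquad D^2 u - du \otimes du - g = -\frac{1}{zL} \, g
\end{equation}
at each point of $U$.
\end{lemma}

\textbf{Proof.}
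The set $U = \{|\nabla u| < \tan \alpha\}$ is open and disjoint from $\partial \Sigma$. For $x \in U$, let
\[D_x = \{(t,v) \in \mathbb{R} \times N_x \Sigma: t^2+|v|^2 < S^2\},\]
where $z$, $S$, $y$, $L$ are evaluated at $x$. For $(t,v) \in D_x$, we define
\[\Phi(x,t,v) = x + z(z+t) \, (\nabla u - x) + v.\]
This map is of class $C^1$. Since $z \, (\nabla u-x)$ is a unit vector whose inner product with $x$ is $-z$, we have
\begin{equation}
\label{norm}
1-|\Phi(x,t,v)|^2 = z^2 - t^2 - |v|^2.
\end{equation}
In particular, $\Phi$ takes values in $B^{k+3}_{\sin \alpha}$. For each $\xi \in B^{k+3}_{\sin \alpha}$, we consider the positive function
\[f_\xi(x) = e^{u(x)} \, (1-\langle \xi,x \rangle)\]
on $\Sigma$. Let $C_x$ be the set of all $(t,v) \in D_x$ such that $f_{\Phi(x,t,v)}$ attains its minimum over $\Sigma$ at $x$. This set is defined by a family of affine inequalities in $(t,v)$, so it is convex and relatively closed.

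We first show that every minimum point of $f_\xi$ arises in this way. The identity
\[|\xi|^2 \, (1-\langle \xi,x \rangle)^2 - (1-|\xi|^2) \, (|\xi|^2-\langle \xi,x \rangle^2) = (|\xi|^2-\langle \xi,x \rangle)^2\]
implies
\[|\nabla \log(1-\langle \xi,x \rangle)|^2 \leq \frac{|\xi|^2-\langle \xi,x \rangle^2}{(1-\langle \xi,x \rangle)^2} \leq \frac{|\xi|^2}{1-|\xi|^2} < \tan^2 \alpha.\]
Hence $\langle \nabla f_\xi,\nu \rangle > 0$ on $\partial \Sigma$, and each minimum point $x$ of $f_\xi$ lies in the interior. At such a point, the component of $\xi$ in $T_x \Sigma$ is $(1-\langle \xi,x \rangle) \, \nabla u$. Thus $\xi$ belongs to the affine space $x + \mathbb{R} \, (\nabla u-x) + N_x \Sigma$. The squared distance of this space from the origin is $1-(1+|\nabla u|^2)^{-1}$. As $|\xi| < \sin \alpha$, it follows that $x \in U$. By (\ref{norm}), we have $\xi = \Phi(x,t,v)$ for a unique $(t,v) \in C_x$.

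We next estimate the Jacobian of $\Phi$. Let $\lambda = z(z+t)$ and
\[M = g + \lambda \, (D^2 u - du \otimes du - g) - \langle A,v \rangle.\]
Let us use $\lambda$ instead of $t$ as a coordinate, and let $e_1,\hdots,e_k$ be an orthonormal basis of $T_x \Sigma$. The derivative of $\Phi$ with respect to $v$ is the identity on $N_x \Sigma$. Modulo $N_x \Sigma$, the other derivatives are
\[\partial_\lambda \Phi = \nabla u - x, \qquad \partial_{e_i} \Phi = M e_i + \lambda \, \langle \nabla u,e_i \rangle \, (\nabla u-x).\]
In the original variables $(x,t,v)$, we therefore have $|\det D\Phi| = z \, |\det M|$.

If $(t,v) \in C_x$ and $\xi = \Phi(x,t,v)$, then the Hessian of $f_\xi$ at $x$ equals $e^u M$. Hence $M \geq 0$ on $C_x$. Since $\Sigma$ is minimal, (\ref{pde}) gives
\[\text{\rm tr} \, M = k + z(z+t) \, (\Delta u - |\nabla u|^2 - k) = k \, \frac{y-t}{L}.\]
Let $J_x = \det M$ on $C_x$, and $J_x = 0$ on $D_x \setminus C_x$. By the arithmetic-geometric mean inequality,
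\begin{equation}
\label{am.gm}
J_x(t,v) \leq j_x(t) := \Big ( \frac{y-t}{L} \Big )^k.
\end{equation}
The function $j_x$ is positive and decreasing on $(-S,S)$. Moreover, $M$ is affine in $(t,v)$, and $\det^{\frac{1}{k}}$ is concave on the cone of nonnegative matrices. Therefore, Lemma \ref{convex} applies to $J_x$ and $j_x$. We denote the corresponding function $E$ by $E_x$.

We now count minimum points. For $x \in \Sigma$, let $m(x)$ be the number of points of $\Sigma$ at which the vector $e^u \, x$ takes the same value as at $x$. This number is finite, and it equals $1$ if $\Sigma$ is embedded. The function $\xi \mapsto \min_\Sigma f_\xi$ is concave. Wherever it is differentiable, its gradient equals $-e^{u(x)} \, x$ for each minimum point $x$ of $f_\xi$. Since $f_\xi(x)$ is determined by the vector $e^{u(x)} \, x$, the sum of $\frac{1}{m}$ over all minimum points of $f_\xi$ is equal to $1$ for almost every $\xi$. The area formula and (\ref{norm}) now yield
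\[\int_{B^{k+3}_{\sin \alpha}} h(1-|\xi|^2) \, d\xi = \int_U \frac{z}{m} \int_{D_x} h(z^2-t^2-|v|^2) \, J_x(t,v) \, dt \, dv\]
for every bounded Borel function $h$. We pass to polar coordinates on both sides and use the identity $|S^{k+2}| = 2\pi \, |B^{k+1}|$. As $h$ is arbitrary, we obtain
\begin{equation}
\label{identity}
|B^{k+1}| \, (1-\sigma)^{\frac{k+1}{2}} = \int_U \frac{z}{m} \, E_x \big ( \sqrt{(z^2-\sigma)_+} \big )
\end{equation}
for almost every $\sigma \in (z_0^2,1)$.

Subtracting two instances of (\ref{identity}), and using Lemma \ref{convex} and $m \geq 1$, we find
\[|\{\xi \in \mathbb{R}^{k+1}: 1-|\xi|^2 \in I\}| \leq \int_U z \int_{\{z^2-t^2 \in I\}} j_x(t) \, dt\]
for almost every interval $I \subset (z_0^2,1)$. As functions of $I$, both sides are finite measures without atoms. Hence the inequality holds for all intervals, and then for all Borel sets. Integrating $\rho$ with respect to these measures gives the first assertion.

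If equality holds with $\rho>0$, then the two measures coincide. By (\ref{identity}), this implies
\[\int_U \frac{z}{m} \, E_x(a) = \int_U z \int_{-a}^a j_x(t) \, dt, \qquad a = \sqrt{(z^2-\sigma)_+},\]
for almost every $\sigma$. By Archimedes' theorem, $\int_{-a}^a j_x \, dt = \frac{1}{2\pi a} \int_{\partial B^3_a} j_x$. It follows that equality holds in (\ref{am.gm}) for almost every $(x,t,v)$. Thus $M = \frac{y-t}{L} \, g$ almost everywhere, and hence everywhere. This is equivalent to (\ref{rigidity}). \\

We will apply Lemma \ref{abp} with two particular weights. Let
\[G_0(\omega) = \frac{L_0^k}{(y_0-\omega)^k \, (z_0+\omega)}, \qquad G_1(\omega) = \frac{L_0^{k-1}}{z_0 \, (y_0-\omega)^{k-1} \, (z_0+\omega)^2}.\]
For $n \in \{0,1\}$ and $0 < s < \sin \alpha$, we define
\[\rho_n(z_0^2+s^2) = \frac{1}{\pi s} \, \text{\rm Re} \, G_n(is).\]
Finally, we put
\[N(z) = \frac{1}{z^2} - \frac{k}{zL} + \frac{k-1}{z_0 L_0}.\]

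\begin{lemma}
\label{residue}
We have $\mathscr{T}\rho_0 = 1$ and $\mathscr{T}\rho_1 = N$ on $(z_0,1]$.
\end{lemma}

\textbf{Proof.}
The substitution $t = S \cos \theta$ gives
\begin{align*}
\frac{L^k}{z} \, \mathscr{T}\rho_n(z)
&= \frac{1}{2\pi} \int_0^{2\pi} (y-S \cos \theta)^k \, G_n(-iS \sin \theta) \, d\theta \\
&= \frac{1}{2\pi i} \int_{\{|\eta|=1\}} (y-t)^k \, G_n(\omega) \, \frac{d\eta}{\eta},
\end{align*}
where $t = \frac{S}{2} \, (\eta^{-1}+\eta)$ and $\omega = \frac{S}{2} \, (\eta^{-1}-\eta)$. These functions satisfy
\[t^2-\omega^2 = S^2, \qquad t-\omega = S\eta, \qquad d\omega = -t \, \frac{d\eta}{\eta}.\]
In the closed unit disk, $y_0-\omega$ vanishes only at $\eta = \frac{y-y_0}{S}$. This zero is simple, and $y-t$ vanishes there as well, so the integrand is regular at this point. It is also regular at the origin, since $(y-t)^k \, G_n(\omega) = O(\eta)$. Hence its only pole in the disk is at $\eta = \frac{z_0-z}{S}$, where $\omega = -z_0$ and $t = -z$. Near this point, we use $\omega$ as a coordinate, so that $t = -\sqrt{S^2+\omega^2}$. We obtain
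\[\frac{L^k}{z} \, \mathscr{T}\rho_n(z) = \underset{\omega=-z_0}{\text{\rm Res}} \, \frac{(y+\sqrt{S^2+\omega^2})^k}{\sqrt{S^2+\omega^2}} \, G_n(\omega).\]
For $n=0$, the residue equals $\frac{L^k}{z}$. For $n=1$, the pole has order two. The derivative of $\sqrt{S^2+\omega^2}$ at $-z_0$ is $-\frac{z_0}{z}$, so the residue equals
\[\frac{L^k}{z_0 z} \, \Big ( -\frac{k z_0}{zL} + \frac{z_0}{z^2} + \frac{k-1}{L_0} \Big ) = \frac{L^k}{z} \, N(z).\]
This proves both identities. \\

\begin{lemma}
\label{model}
We have $N = F - (k-1) \tan \alpha \cot r$. Moreover,
\begin{align*}
\int_{B^{k+1}_{\sin \alpha}} \rho_0(1-|\xi|^2) \, d\xi &= V(r), \\
\int_{B^{k+1}_{\sin \alpha}} \rho_1(1-|\xi|^2) \, d\xi &= \tan \alpha \, \big ( P(r) - (k-1) \cot r \, V(r) \big ).
\end{align*}
\end{lemma}

\textbf{Proof.}
Let $q = \frac{\sin \alpha}{\sin \beta}$. For $b \in (0,\beta]$, we define $a \in (0,\alpha]$ by $\sin a = q \sin b$, and we put $z = \cos a$ and $\theta = a+b$. Then $y = q \cos b$. The addition formulas give $\sin \theta = L \sin b$ and $q \cos \theta = zL-1$. Consequently,
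\[\frac{d\theta}{db} = \frac{L}{z}, \qquad \frac{da}{d\theta} = 1-\frac{z}{L}, \qquad \tan a \cot \theta = 1-\frac{1}{zL}.\]
For $b=\beta$, the last identity gives the first assertion. The last two identities also imply
\begin{equation}
\label{model.flux}
\frac{d}{d\theta} \big ( P(\theta) \tan a \big ) = P(\theta) \, F(z).
\end{equation}

We now use polar coordinates in $\mathbb{R}^{k+1}$, centered at a point $Q$ with $|Q| = q > \sin \alpha$. Consider a ray from $Q$ which makes an angle $b$ with the direction of the origin. It meets $B^{k+1}_{\sin \alpha}$ precisely when $b<\beta$. In that case, the point $\xi$ on the ray at distance $y-t$ from $Q$ satisfies $1-|\xi|^2 = z^2-t^2$. Therefore,
\begin{align*}
\int_{B^{k+1}_{\sin \alpha}} \rho_n(1-|\xi|^2) \, d\xi
&= |S^{k-1}| \int_0^\beta \frac{L^k}{z} \, \mathscr{T}\rho_n(z) \, \sin^{k-1} b \, db \\
&= \int_0^r \mathscr{T}\rho_n(z) \, P(\theta) \, d\theta.
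\end{align*}
The remaining assertions follow from Lemma \ref{residue} and (\ref{model.flux}). \\

From now on, we regard $\beta$ as a function of $\alpha$. If $k \leq 4$, we take $0 < \alpha < \frac{\pi}{2}$ and $\beta=\alpha$. If $k \geq 5$, we put
\[\alpha_k = \arctan \frac{9(k-1)}{k}, \qquad \beta_k = \frac{3}{k},\]
so that $\alpha_k+\beta_k = R_k$. In this case, we take $0 < \alpha \leq \alpha_k$, and we define $\beta$ by $\frac{\tan \beta}{\tan \alpha} = \frac{\tan \beta_k}{\tan \alpha_k}$.

\begin{lemma}
\label{positivity}
With these choices, $\rho_1>0$. If $k \geq 5$, then also $\rho_0>0$.
\end{lemma}

\textbf{Proof.}
The complex numbers $G_0(is)$ and $G_1(is)$ have arguments
\begin{align*}
\Theta_0 &= k \arctan \frac{s}{y_0} - \arctan \frac{s}{z_0}, \\
\Theta_1 &= (k-1) \arctan \frac{s}{y_0} - 2 \arctan \frac{s}{z_0}.
\end{align*}
If $k \leq 4$, then $y_0=z_0$ and $|\Theta_1| = |k-3| \arctan \frac{s}{z_0} < \frac{\pi}{2}$.

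Suppose that $k \geq 5$. Since $\Theta_1 < \Theta_0$, it suffices to show that $\Theta_0 < \frac{\pi}{2}$ and $\Theta_1 > -\frac{\pi}{2}$. Let $a = \tan \alpha_k \geq \frac{36}{5}$ and $b = \tan \beta_k < 1$. Then $\frac{s}{z_0} = \tau a$ and $\frac{s}{y_0} = \tau b$ for some $\tau \in (0,1)$. The derivative of $\Theta_0$ with respect to $\tau$ has the same sign as $kb-a + ab \, (ka-b) \, \tau^2$, which is increasing in $\tau$. Hence the maximum of $\Theta_0$ on $[0,1]$ is attained at an endpoint. At $\tau=0$ we have $\Theta_0=0$, and at $\tau=1$ we have
\[\Theta_0 = 3 - \frac{\pi}{2} + \arctan \frac{1}{a} < 3 + \frac{5}{36} - \frac{\pi}{2} < \frac{\pi}{2}.\]
Next, $\arctan(\tau b) \geq \tau \beta_k$ by concavity, and $(k-1) \, \beta_k = \frac{a}{3}$. Therefore,
\[\Theta_1 \geq \min_{w \geq 0} \Big ( \frac{w}{3} - 2 \arctan w \Big ) = \frac{\sqrt{5}}{3} - \arcsin \frac{2}{3} - \frac{\pi}{2} > -\frac{\pi}{2}.\]
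Here, the minimum is attained at $w = \sqrt{5}$, and $\arcsin \frac{2}{3} < 0.73 < \frac{\sqrt{5}}{3}$. \\

We can now prove the inequality in Theorem \ref{main.theorem}. The first step is to find a value of $\alpha$ for which the constant in Lemma \ref{existence} is $c = \tan \alpha$. As $\alpha \to 0$, we have $z_0 \to 1$, while $y_0$ converges to a positive limit $\bar{y}$. Hence $F$ converges uniformly to $\frac{k \bar{y}}{1+\bar{y}} > 0$. In view of (\ref{flux}), we have $c > \tan \alpha$ when $\alpha$ is small. If $c = \tan \alpha$ never occurs, then by continuity $c > \tan \alpha$ for all admissible $\alpha$. We show that this is impossible.

If $k \geq 5$, we take $\alpha = \alpha_k$ and apply Lemma \ref{abp} to $\rho_0$, which is positive by Lemma \ref{positivity}. Lemmas \ref{residue} and \ref{model} then give $V(R_k) \leq |U| \leq |\Sigma|$, contrary to our hypothesis.

If $k \leq 4$, then $L=2z$. Consequently,
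\[N = \frac{k-1}{2z_0^2} - \frac{k-2}{2z^2} \leq \frac{k-1}{2z_0^2}, \qquad -\tan \alpha \cot r = \frac{1}{2z_0^2}-1.\]
Applying Lemma \ref{abp} to $\rho_1$ and discarding the positive term $\tan \alpha \, P(r)$, we obtain $(1-2\cos^2 \alpha) \, V(2\alpha) \leq |\Sigma|$. In the limit $\alpha \to \frac{\pi}{2}$, this gives $V(\pi) \leq |\Sigma|$, which is again a contradiction.

We may thus fix $\alpha$ so that $c = \tan \alpha$. On $\Sigma \setminus U$, we have
\[N(z) = N(z_0) = \frac{y_0}{z_0^2 L_0} > 0.\]
Using (\ref{flux}) and Lemmas \ref{abp}--\ref{positivity}, we conclude that
\begin{align}
\label{final}
\tan \alpha \, \big ( |\partial \Sigma| - (k-1) \cot r \, |\Sigma| \big )
&= \int_\Sigma N(z) \geq \int_U \mathscr{T}\rho_1(z) \notag \\
&\geq \tan \alpha \, \big ( P(r) - (k-1) \cot r \, V(r) \big ).
\end{align}
Since $|\Sigma| = V(R)$, it follows from (\ref{final}) and (\ref{concavity}) that $|\partial \Sigma| \geq P(R)$.

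Finally, suppose that $|\partial \Sigma| = P(R)$. Then both inequalities in (\ref{final}) are equalities. The first of them shows that $\Sigma \setminus U$ has measure zero. The second shows that (\ref{rigidity}) holds on $U$, and hence on all of $\Sigma$. In particular, $\Sigma$ is immersed in a totally geodesic $S^k$, and the function $\varphi = e^{-u}$ satisfies
\[D^2 \varphi + \varphi \, g = \mu \, g, \qquad \mu = \frac{\varphi}{zL}.\]
The differential of the vector-valued function $e = \nabla \varphi + (\varphi-\mu) \, x$ is $-x \, d\mu$. Thus $dx \wedge d\mu = 0$. Since $k \geq 2$, both $\mu$ and $e$ are constant, and $\varphi = \mu + \langle e,x \rangle$. Now $\varphi = \mu zL \geq \mu z_0 L_0$ on $\Sigma$. On $\partial \Sigma$, equality holds and $\nabla \varphi \neq 0$. Hence
\[B = \{x \in S^k: \mu + \langle e,x \rangle \geq \mu z_0 L_0\}\]
is a geodesic ball, and the immersion is a local isometry from $\Sigma$ to $B$ which takes $\partial \Sigma$ to $\partial B$. Such a map is a covering, and therefore an isometry. Conversely, every totally geodesic ball attains equality. The proof of Theorem \ref{main.theorem} is complete.

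\section{Proof of Corollary \ref{free.boundary}}

Let $o$ be the center of a ball of radius $R$ in $\Omega$, and let $r$ now denote the distance from $o$ in $S^{k+2}$. At each point of $\partial \Omega$, the outward unit normal $\nu$ determines a hemisphere $\{\langle \cdot,\nu \rangle \leq 0\}$ which contains $\Omega$. Hence $\langle o,\nu \rangle \leq -\sin R$, and $r<\pi$ on $\bar{\Omega}$.

The function $f = \frac{V}{P}$ satisfies $f' + (k-1) f \cot r = 1$. Moreover,
\[k \, V(r) \cos r \leq k \int_0^r P(s) \cos s \, ds = P(r) \sin r,\]
so that $f' - f \cot r = 1 - kf \cot r \geq 0$. It follows that $\frac{f}{\sin r}$ is nondecreasing on $(0,\pi)$, and that $f$ is strictly increasing on $(0,\frac{\pi}{2})$. Let $W = f(r) \, \frac{\partial}{\partial r}$. Then
\[\text{\rm div}_\Sigma W = 1 - (f' - f \cot r) \, (1-|\nabla r|^2) \leq 1,\]
where $\nabla$ is the gradient on $\Sigma$. Along $\partial \Sigma$, we have $r \geq R$, and therefore
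\[\langle W,\nu \rangle = -\frac{f(r)}{\sin r} \, \langle o,\nu \rangle \geq f(R).\]
Since $\Sigma$ is minimal and has conormal $\nu$, the divergence theorem gives $|\Sigma| \geq f(R) \, |\partial \Sigma|$. If $|\Sigma| = V(R')$ for some $R'<R$, then Theorem \ref{main.theorem} implies
\[V(R') \geq f(R) \, P(R') > f(R') \, P(R') = V(R'),\]
which is absurd. Thus $|\Sigma| \geq V(R)$.

\end{document}
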